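\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\renewcommand{\vec}[1]{\mathbf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Apollonian foams as isoperimetric clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of planar isoperimetric clusters with any finite or infinite number of regions, when finitely many areas are arbitrary and the others are small and decay at a sufficiently high polynomial rate. Every minimizer is an Apollonian foam: it arises from a finite cluster by inserting M\"obius images of the Reuleaux triangle at triple junctions, one after another. This gives explicit minimal clusters with infinitely many regions for the classical perimeter. For a self-similar choice of areas the minimizer is unique, and its regions accumulate on a Cantor set of positive Hausdorff dimension.
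\end{abstract}

\maketitle

\section{Introduction}

Given $N\in\N\cup\{\infty\}$, a planar \emph{$N$-cluster} is a family $\vec E=(E_k)_{k=1}^N$ of essentially disjoint Borel subsets of $\R^2$ of finite total area, called its \emph{regions}. With $E_0$ denoting the complement of their union, its areas and its perimeter are
\[
\vec m(\vec E):=(|E_k|)_{k=1}^N,\qquad P(\vec E):=\frac12\sum_{k\ge0}P(E_k).
\]
The cluster is \emph{minimal}, or \emph{isoperimetric}, when no cluster with the same areas has smaller perimeter.

For finite $N$ minimal clusters exist and consist of finitely many circular arcs meeting in threes at $120$ degrees \cite{Morgan,Maggi}. For $N=\infty$, Novaga, Paolini, Stepanov and Tortorelli obtained generalized minimizers in homogeneous spaces \cite{NPST1}, and then true minimizers in the plane under the condition $\sum_k|E_k|^{1/2}<\infty$, which is necessary for finite perimeter \cite{NPST2}. These are existence results, and they do not say what the minimizers look like.

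Minimizers have been identified for two and three planar regions \cite{Foisy,Wich} and for four regions of equal area \cite{PT}. After the work of Milman and Neeman \cite{MN}, the recent preprints \cite{Wang,Xu} settle the case of $N\le n+1$ regions in $\R^n$. For large $N$ even Heppes's question whether the regions are connected \cite[Problem 5]{SM} is open. As for $N=\infty$, it is observed in \cite{NPST2} that the Apollonian packing of discs is minimal for certain fractional perimeters, but that its classical perimeter is infinite. We know of no earlier explicit infinite minimal cluster for the classical perimeter.

Here we show that the Apollonian construction does solve the classical problem, once discs are replaced by curvilinear triangles. Fix any areas $a_1,\dots,a_K$ with $K\ge2$, and let the remaining ones be small, nonincreasing and such that
\[
a_{3k-4}\le\theta a_k\qquad(k>K),
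\]
where $\theta$ is an absolute constant. Then \emph{every} minimal cluster is obtained from a $K$-cluster by successively opening triple junctions into M\"obius images of the Reuleaux triangle (Theorem~\ref{th:main}). The number of regions may be finite or infinite, and the areas $1,1,2^{-\alpha},3^{-\alpha},\dots$ are covered for all large $\alpha$. For $K\le3$ all regions are connected and there are no empty chambers. For a self-similar sequence of areas the minimizer is unique, and Plateau's laws fail on a Cantor set of positive dimension (Theorem~\ref{th:selfsimilar}). So the regularity of finite clusters does not extend to infinite ones.

That a triangle can be inserted at a junction without destroying equilibrium is the decoration theorem of foam physics \cite{WH,Mouk}. That a single Reuleaux triangle at a junction is locally isoperimetric is shown in \cite{NPT}. The difficulty is to obtain global minimality with unboundedly many regions of comparable size at each of infinitely many scales. Two observations make this possible. First, the Reuleaux triangle has constant width, so the paired calibration of a junction \cite{LM} combines with the Wulff inequality into a sharp bound for \emph{any} family of small regions. Second, we allow small regions to be discarded at a price slightly above the cost of a triangle. The relaxed problem can be solved by local arguments, and counting junctions then shows that nothing is discarded. The cost of this approach is that $\theta$ is not explicit. Slowly decaying areas and higher dimensions remain open.

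The paper is organized as follows. Section~\ref{sec:not} fixes notation. Section~\ref{sec:quasi} contains the lower bound and the compactness properties of quasiminimal clusters, and Section~\ref{sec:corners} describes such clusters near a junction. The main theorem is proved in Section~\ref{sec:main} and applied in Section~\ref{sec:ex}. Two lemmata on circles are left to the appendix.

\section{Notation and preliminaries}\label{sec:not}

We identify $\R^2$ with $\mathbb C$, and sets that differ by a null set. Constants $C$, $c$ and those in $O(\cdot)$ are absolute unless otherwise stated. The index of a region is its \emph{label}. For a countable partition of locally finite perimeter, $\HH^1$-almost every point of $\partial^*E_i$ lies on exactly one other $\partial^*E_j$, with opposite outer normal, and
\[
P(\vec E,U)=\sum_{i<j}\HH^1(\partial^*E_i\cap\partial^*E_j\cap U)
\]
\cite[Theorem 4.17]{AFP}. In particular, merging regions does not increase the perimeter.

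Fix vectors $e_1,e_2,e_3$ with zero sum and $|e_i-e_j|=1$ for $i\ne j$, and put
\[
S_i:=\{z: e_i\cdot z>e_j\cdot z\text{ for }j\ne i\},\qquad W:=\bigcap_{i=1}^3B_1(-e_i).
\]
Thus $\vec S=(S_1,S_2,S_3)$ is the standard triple junction, and $W$ is the Reuleaux triangle with vertices $-e_i$. Its area is $(\pi-\sqrt3)/2$. We set
\[
c_0:=2\sqrt{|W|}=1.679\ldots<\tfrac{17}{10}<\sqrt\pi .
\]
The support function $w$ of $W$ satisfies
\begin{equation}\label{eq:width}
w(\nu)+w(-\nu)=1,\qquad w(\nu)\le1-e_i\cdot\nu\qquad(|\nu|=1).
\end{equation}
Equality holds in the second relation exactly on the arc $N_i$ of unit vectors within $30$ degrees of $e_i$. These are the outer normals of the $i$-th side of $W$, and also the unit vectors having nonnegative product with all of $S_i$.

A \emph{triod} at $v$ is a partition $\vec Y=\Phi(\vec S)$, where
\[
\Phi(z)=v+\frac{uz}{1+\gamma z},\qquad |u|=1,\quad\gamma\in\mathbb C .
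\]
The ray with unit direction $d$ is mapped to an arc of curvature $-2\operatorname{Im}(\gamma d)$. Hence three circular arcs (possibly straight) leaving $v$ at $120$ degrees bound a triod exactly when their signed curvatures sum to zero, and $|\gamma|$ is then comparable to the largest curvature. For $|\gamma|t\le1/2$ the \emph{decorated triod} $\vec Y^t$ consists of the sets $\Phi(S_i\setminus tW)$ and the \emph{triangle} $\Phi(tW)\subset B_t(v)$. It coincides with a triod near each vertex of the triangle. Since $P(W)=\pi$ and $|e_i|=1/\sqrt3$,
\begin{equation}\label{eq:cost}
\begin{aligned}
|\Phi(tW)|&=|W|t^2\,(1+O(|\gamma|t)),\\
P(\vec Y^t,B_t(v))-P(\vec Y,B_t(v))&=c_0|\Phi(tW)|^{1/2}(1+O(|\gamma|t)).
\end{aligned}
\end{equation}

\begin{definition}[Apollonian clusters]
A finite bounded cluster is \emph{regular} if its boundary consists of finitely many circular arcs and it coincides with a triod near each of their endpoints, called \emph{vertices}. If it equals a triod $\vec Y$ in $B_t(v)$, \emph{decorating} $v$ means replacing $\vec Y$ there by $\vec Y^t$.

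An $N$-cluster $\vec E$ is \emph{Apollonian} with \emph{base} $\vec F^K$ if there are regular $k$-clusters $\vec F^k$, for the integers $k\in[K,N]$, with the following properties. For $k>K$ the cluster $\vec F^k$ is obtained by decorating a vertex of $\vec F^{k-1}$ with a triangle labelled $k$. Moreover $E_j=\bigcap_{k\ge\max(j,K)}F_j^k$ for every $j\ge1$.
\end{definition}

We shall use the following known facts.

\begin{theorem}\label{th:known}
\begin{itemize}
\item[(i)] A minimal $K$-cluster with $2\le K<\infty$ and positive areas is regular and has connected boundary \cite{Morgan}.
\item[(ii)] If $b_k\ge0$ and $\sum_k\sqrt{b_k}<\infty$, there is a minimal cluster $\vec E$ with these areas whose regions lie in a disc of radius $P(\vec E)$ \cite[Theorem 3.1]{NPST2}.
\item[(iii)] Let $\vec E^n$ be $K$-clusters with fixed areas and bounded perimeters. Along a subsequence there are at most countably many clusters, each an $L^1_{\rm loc}$ limit of translates of $\vec E^n$, whose areas add up to $\vec m(\vec E^n)$ and whose perimeters add up to at most $\liminf_nP(\vec E^n)$ \cite[Theorem 4.2]{NPST1}.
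\item[(iv)] For $|G|<\infty$ one has $P_W(G):=\int_{\partial^*G}w(\nu_G)\,d\HH^1\ge c_0\sqrt{|G|}$, with equality only if $G$ is null or of the form $z+tW$, $t>0$ \cite{FM}.
\item[(v)] Suppose that $P(A_n,B)\le P(A,B)+\Lambda|A\triangle A_n|$ whenever $A\triangle A_n\Subset B$, and that $A_n$ converges in $L^1(B)$ to a set bounded in $B$ by a smooth arc. Then, locally in $B$ and for large $n$, $\partial A_n$ is a $C^1$ graph over this arc and converges to it. If $A_n$ is also minimal under area preserving variations, the graph has constant curvature \cite[Chapters 17, 21 and 26]{Maggi}.
\end{itemize}
\end{theorem}

\section{Lower bounds and compactness}\label{sec:quasi}

\subsection{The cost of small regions at a junction}

\begin{lemma}[calibration]\label{lm:calib}
Let $U$ be bounded and open, and let $\vec F=(F_1,F_2,F_3,G_1,G_2,\dots)$ be a partition of the plane of locally finite perimeter with $F_i=S_i$ outside a compact subset of $U$. Then
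\[
P(\vec F,U)-P(\vec S,U)=\sum_kP_W(G_k)+\mathcal R\ \ge\ c_0\sum_k\sqrt{|G_k|},
\]
where
\begin{align*}
\mathcal R:={}&\sum_{i<j}\int_{\partial^*F_i\cap\partial^*F_j}\big(1-(e_j-e_i)\cdot\nu_{F_i}\big)\,d\HH^1\\
&+\sum_{i,k}\int_{\partial^*F_i\cap\partial^*G_k}\big(1-e_i\cdot\nu_{G_k}-w(\nu_{G_k})\big)\,d\HH^1\ \ge0 .
\end{align*}
\end{lemma}

\begin{proof}
By the divergence theorem, $-\sum_i\int_{U\cap\partial^*F_i}e_i\cdot\nu_{F_i}\,d\HH^1$ is unchanged when each $F_i$ is replaced by $S_i$. It therefore equals $P(\vec S,U)$. Subtract it from $P(\vec F,U)$, interface by interface. An interface between $G_k$ and $G_l$ has weight $1=w(\nu_{G_k})+w(\nu_{G_l})$, and the identity follows. The inequalities come from \eqref{eq:width} and Theorem~\ref{th:known}(iv).
\end{proof}

\subsection{Quasiminimal clusters}

\begin{definition}[quasiminimality]
Let $\lambda\in[c_0,17/10]$, $R>0$ and $\Lambda_k\ge0$, with $\Lambda_0=0$. Put
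\[
\omega_k(x):=\Lambda_kx\quad(x\ge0),\qquad \omega_k(x):=\min\{\Lambda_k|x|,\lambda\sqrt{|x|}\}\quad(x<0).
\]
A cluster $\vec E$ of finite perimeter is \emph{quasiminimal} with price $\lambda$ at scale $R$ if, for every disc $B$ of radius at most $R$,
\begin{gather}
\Lambda_k^2\,|E_k\cap B|\le32\qquad\text{for all }k,\label{eq:Q1}\\
P(\vec E)\le P(\vec E')+\sum_k\omega_k\big(|E'_k\cap B|-|E_k\cap B|\big)\label{eq:Q2}
\end{gather}
whenever $\vec E'=\vec E$ outside $B$.
\end{definition}

A dilation by a factor $s$ preserves this property, with $R$ and $\Lambda_k$ replaced by $sR$ and $\Lambda_k/s$. In the rest of this section and in the next one, $\vec E$ is quasiminimal and discs have radius at most $R$.

\begin{lemma}[density]\label{lm:dens}
For every disc $B$ of radius $r$ one has
\[
P(\vec E,B)+\sum_k\sqrt{|E_k\cap B|}\le Cr .
\]
\end{lemma}

\begin{proof}
Let $M$ denote the sum. The isoperimetric inequality for the sets $E_k\cap B$ gives $\sqrt\pi M\le P(\vec E,B)+\pi r$, so $M$ is finite. Assigning $B$ to $E_0$ gives $P(\vec E,B)\le2\pi r+\lambda M$. It remains to use $\lambda\le17/10<\sqrt\pi$.
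\end{proof}

The next statement is a variant of Leonardi's infiltration lemma \cite{Leo}.

\begin{lemma}[infiltration]\label{lm:inf}
There is an absolute $\delta>0$ with the following property. Let $i,j$ be labels, possibly equal, with $\Lambda_ir\le1$ and $\Lambda_jr\le1$. If $|B_r(x)\setminus(E_i\cup E_j)|\le\delta r^2$, then $|B_{r/2}(x)\setminus(E_i\cup E_j)|=0$.
\end{lemma}

\begin{proof}
Let $r=1$ and $x=0$. For $k\ne i,j$ put $m_k(s):=|E_k\cap B_s|$, and let $m:=\sum m_k$. Assign $B_s\setminus(E_i\cup E_j)$ either to $E_i$ or to $E_j$. Inside $B_s$, an interface between two of the other regions disappears in both competitors, and an interface between one of them and $E_i$ or $E_j$ disappears in at least one. For almost every $s$ the length added on $\partial B_s$ is at most $m'(s)$. Averaging \eqref{eq:Q2} over the two competitors gives
\[
\frac12\sum_{k\ne i,j}P(E_k,B_s)\le m'+m+\lambda\sum_{k\ne i,j}\sqrt{m_k}.
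\]
Since $2\sqrt{\pi m_k}\le P(E_k,B_s)+m_k'$ and $\sum\sqrt{m_k}\ge\sqrt m$, we get $(\sqrt\pi-\lambda)\sqrt m\le\frac32m'+m$. For small $\delta$ this yields $(\sqrt m)'\ge c$ almost everywhere on $\{m>0\}$. Thus $m(1/2)>0$ would force $m(1)\ge c^2/4>\delta$.
\end{proof}

\begin{lemma}[improved convergence]\label{lm:conv}
Let $\vec F=(F_1,\dots,F_p)$ be a partition of a bounded open set $U$ by finitely many circular arcs, equal to a triod near each of its vertices in $U$. Let $U'\Subset U$ be open and contain these vertices. Let $\vec E^n$ be quasiminimal at a common scale, and suppose that, after relabelling, $E_i^n\cap U\to F_i$ in $L^1$ and $\sup_n\Lambda_i^n<\infty$ for $i=1,\dots,p$.

Then for large $n$ one has $\vec E^n=\vec F^n$ in $U'$ outside discs of infinitesimal radii around the vertices. Here $\vec F^n$ is obtained from $\vec F$ by moving each arc to a nearby circle, these circles converge as $n\to\infty$, and $\vec F^n$ is a triod near each of its vertices.
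\end{lemma}

\begin{proof}
Cover a compact subset of $U$ containing no vertex by small discs whose doubles meet at most one arc and at most two regions of $\vec F$. By Lemma~\ref{lm:inf}, for large $n$ only the corresponding regions of $\vec E^n$ occur in each disc. By \eqref{eq:Q2} and Theorem~\ref{th:known}(v), two such regions are separated by one circular arc converging to that of $\vec F$. Overlapping arcs lie on the same circle.

Hence $\vec E^n$ consists of three arcs in a fixed small annulus around each vertex of $\vec F$. By Lemma~\ref{lm:balance} their circles are balanced, in the sense of the appendix. Two of them cross near the vertex, because their limits cross transversally. The third then passes through the same point, and the three bound a triod. Finally, exhaust the complement of the vertices by compact sets.
\end{proof}

\section{Structure of corners}\label{sec:corners}

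\begin{definition}[corners]
A pair $(v,\rho)$ with $\rho\le R$ is an \emph{$\eps$-corner} of $\vec E$ if $\vec E$ coincides in $B_\rho(v)\setminus B_{\rho/2}(v)$ with a triod $\vec Y$ at $v$ such that $|\gamma|\rho\le\eps$, and $\Lambda_i\rho\le\eps$ for each of the three labels $i$ of $\vec Y$. All other labels are called \emph{foreign} to the corner.
\end{definition}

\begin{proposition}[dichotomy]\label{pr:dich}
For every $\sigma\in(0,1/100)$ there is $\eps(\sigma)>0$ with the following property. If $\lambda\le c_0+\eps(\sigma)$ and $(v,\rho)$ is an $\eps(\sigma)$-corner, then one of the following holds.
\begin{itemize}
\item[(a)] $\vec E=\vec Y$ in $B_\rho(v)\setminus B_{\rho/4}(v)$, so that $(v,\rho/2)$ is again such a corner.
\item[(b)] For some $t\in[\rho/6,\rho]$ one has $\vec E=\vec Y^t$ in $B_\rho(v)$ outside the discs of radius $\sigma t/2$ around the vertices of the triangle, which carries a foreign label.
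\end{itemize}
\end{proposition}

\begin{proof}
Take $\eps_n$-corners of clusters $\vec E^n$, with $\eps_n\to0$ and $\lambda_n\to c_0$. It suffices to show that (a) or (b) holds along a subsequence. Normalize so that $v=0$, $\rho=1$ and $u=1$. Then $\Phi_n^{-1}$ tends to the identity in $C^1(\bar B_1)$.

{\sc Step 1: compactness.} Map $\vec E^n$ in $B_1$ by $\Phi_n^{-1}$ and extend the image by $\vec S$. We obtain a partition $(F_1^n,F_2^n,F_3^n,G_1^n,G_2^n,\dots)$, with the foreign regions $G_l^n$ ordered by decreasing area. Use the triod as a competitor in \eqref{eq:Q2}. Lengths and $\sum_l|G^n_l|^{1/2}$ are bounded by Lemma~\ref{lm:dens}, so Lemma~\ref{lm:calib} gives
\begin{equation}\label{eq:excess}
\mathcal R_n+\sum_l\Big(P_W(G_l^n)-c_0\sqrt{|G_l^n|}\Big)\to0 .
\end{equation}
Moreover $|G_l^n|\le C/l^2$. Hence a subsequence converges in $L^1_{\rm loc}$ to a partition $(F_1,F_2,F_3,G_1,\dots)$ of locally finite perimeter, equal to $\vec S$ outside $B_{1/2}$. By \eqref{eq:excess}, semicontinuity and Theorem~\ref{th:known}(iv), each nonnull $G_l$ has the form $z+tW$.

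{\sc Step 2: the limit.} The integrands in $\mathcal R_n$ are continuous nonnegative functions of the normal, and they vanish only if $\nu_{F^n_i}\in-N_i$. Since the lengths in $B_1$ are bounded, \eqref{eq:excess} implies
\[
\int_{\partial^*F_i^n}(\nu_{F^n_i}\cdot d)_+\,d\HH^1\to0\qquad\text{for all }d\in\bar S_i .
\]
So the indicator function of $F_i$ is nondecreasing in all directions of $\bar S_i$. This has two consequences. First, $\nu_{F_i}\in-N_i$ almost everywhere. Second, $F_i\subset S_i$, because every point outside $\bar S_i$ can be moved to infinity parallel to an edge of $S_i$ without entering $\bar S_i$.

Let $G_l=z+tW$ with $t>0$. By strict convexity its boundary meets that of any other nonnull $G_{l'}$ in at most one point. Almost all of it therefore lies on the sets $\partial^*F_i$. The arcs $N_i$ are disjoint, so the $i$-th side of $G_l$ lies on $\partial^*F_i$, and hence in $\bar S_i$. Thus the vertex $z-te_i$ lies on the ray spanned by $-e_i$, for $i=1,2,3$, which forces $z=0$. It follows that at most one $G_l$ is nonnull, and the limit is $\vec S^t$ with $0\le t\le\sqrt3/2$, where $\vec S^0:=\vec S$.

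{\sc Step 3: conclusion.} If $t<1/5$, apply Lemma~\ref{lm:conv} in $B_1\setminus\bar B_{1/8}$. The three arcs it provides overlap those of the triod, and (a) follows.

If $t\ge1/5$, the weight of the label of $G_1^n$ is bounded by \eqref{eq:Q1}, so Lemma~\ref{lm:conv} applies in $B_1$. The three outer arcs it provides continue those of the triod. By Lemma~\ref{lm:decor}, the three inner arcs bound $\Phi_n(t_nW)$ with $t_n\to t$. This is (b).
\end{proof}

Proposition~\ref{pr:dich} cannot be iterated as it stands. The new corners are only $C\sigma$-corners, whereas $\eps(\sigma)$ may be far smaller than $\sigma$. The following theorem closes this gap by using the positive pressure of the triangle.

\begin{theorem}[corners reproduce themselves]\label{th:corner}
For every sufficiently small $\sigma>0$ there is $\eps\in(0,\sigma]$ such that the following holds for the price $\lambda:=c_0+\eps^2$. If $(v,\rho)$ is an $\eps$-corner, then either $\vec E=\vec Y$ in $B_\rho(v)$, or there are $t\in(0,\rho]$, $\rho'\le\sigma t$ and a foreign label $k$ such that:
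\begin{itemize}
\item[(i)] $\vec E=\vec Y^t$ in $B_\rho(v)$ outside the discs $B_{\rho'/2}(v_l)$, where $v_1,v_2,v_3$ are the vertices of the triangle, which has label $k$;
\item[(ii)] $\Lambda_kt\le8$, and each $(v_l,\rho')$ is an $\eps$-corner.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\sigma_1$ be a small absolute constant, to be fixed in Step~2. Take $\sigma$ much smaller than $\sigma_1$ and $\eps(\sigma_1)$, and put $\eps:=\min\{\sigma,\eps(\sigma)\}$.

{\sc Step 1.} Apply Proposition~\ref{pr:dich} repeatedly. If (a) always occurs, then $\vec E=\vec Y$ in $B_\rho(v)$. Otherwise (b) provides $t$ and $k$, and $\Lambda_kt\le8$ by \eqref{eq:Q1}. The triod $\vec Z$ of $\vec Y^t$ at a vertex $v_l$ has a parameter $\zeta$ with $|\zeta|\le C/t$. Its labels are $k$ and two labels $i,j$ with $\Lambda_i,\Lambda_j\le\eps/t$. Therefore $(v_l,\sigma t)$ is an $\eps(\sigma_1)$-corner.

We claim that if $(v_l,r)$ is such a corner with $r\le\sigma t$, and (b) holds for it with $\sigma_1$ in place of $\sigma$, then $r\le C_1\eps^2t$ with $C_1$ absolute. Granting this, we may keep halving the radius until it reaches a value $\rho'\le C_1\eps^2t$. Since $\eps$ is small, $(v_l,\rho')$ is an $\eps$-corner, and the theorem follows.

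{\sc Step 2: proof of the claim.} Normalize so that $v_l=0$, $r=1$ and $u=1$. Then $t\ge1/\sigma$. In $B_1$ we have $\vec E=\vec Z^s$, with $s\in[1/6,1]$, outside three discs of radius $\sigma_1$. Let $g$ be the label of the new triangle. For $h\ne i,j,k$ put $m_h:=|E_h\cap B_1|$, and let
\[
M:=\sum_{h\ne i,j,k}\sqrt{m_h},\qquad D:=P(\vec E,B_1)-P(\vec Z,B_1).
\]
By Lemma~\ref{lm:dens}, $M\le C$ and $\sum_{h\ne i,j,k,g}\sqrt{m_h}\le C\sigma_1$.

For an upper bound on $D$, replace $\vec E$ by $\vec Z$ in $B_1$. The area of $E_k$ grows by
\[
\mu=\tfrac13|W|s^2+O(\sigma_1+\sigma)\ge\tfrac1{200}.
\]
Restore it on the side of the large triangle that separates $k$ from $i$, by replacing the middle third of this side with a flatter arc having the same endpoints. For such arcs the derivative of length with respect to area is the curvature. This stays above $1/(2t)$, because $\mu\le\pi\sigma^2t^2$. So \eqref{eq:Q2}, applied in $B_\rho(v)$, gives
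\begin{equation}\label{eq:up}
D\le\lambda M-\frac1{400\,t}+\frac{C\eps}t .
\end{equation}

For a lower bound, straighten $\vec Z$ by $\Psi(z):=z/(1-\zeta z)$. On $B_1$ one has $|\Psi'|=1+2\operatorname{Re}(\zeta z)+O(t^{-2})$. Hence $\Psi$ changes $D$ by
\[
2\operatorname{Re}\Big(\zeta\Big(\int_{B_1\cap\partial^*\vec E}z\,d\HH^1-\int_{B_1\cap\partial\vec Z}z\,d\HH^1\Big)\Big)+O(t^{-2}),
\]
where $\partial^*\vec E$ is the union of the interfaces. For $\vec S^s$ and $\vec S$ these first moments vanish by symmetry, and so does that of the set $sW$. By Lemma~\ref{lm:dens}, the two moments above and $\int_{E_g\cap B_1}z$ are therefore $O(\sigma_1+\sigma)$. Consequently $\Psi$ changes $D$ and $\sqrt{m_g}$ by $O((\sigma_1+\sigma)/t)$. It multiplies the other $\sqrt{m_h}$ by $1+O(1/t)$, which changes their sum by $O(\sigma_1/t)$. Lemma~\ref{lm:calib}, applied to the image, now yields
\begin{equation}\label{eq:low}
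D\ge c_0M-\frac{C(\sigma_1+\sigma)}t .
\end{equation}

Combining \eqref{eq:up} and \eqref{eq:low} gives $1/400\le C\eps^2t+C\sigma_1$, with $C$ independent of $\sigma_1$. Fixing $\sigma_1$ small, we get $1\le C_1\eps^2t$, as claimed.
\end{proof}

\section{Structure of isoperimetric clusters}\label{sec:main}

\begin{theorem}[minimal clusters are Apollonian]\label{th:main}
There is an absolute constant $\theta\in(0,1)$ such that, for every $K\ge2$ and all $a_1,\dots,a_K>0$, there is $\eta>0$ with the following property. Let $K<N\le\infty$, and let the positive areas $a_k$, $K<k\le N$, satisfy
\begin{equation}\label{eq:decay}
\eta\ge a_{K+1}\ge a_{K+2}\ge\cdots,\qquad a_{3k-4}\le\theta a_k\quad\text{for }k>K,\ 3k-4\le N .
\end{equation}
Then every minimal $N$-cluster with areas $(a_k)$ is Apollonian. Its base has the combinatorial type of a minimal $K$-cluster with areas $a_1,\dots,a_K$.

The triangle labelled $k$ has parameter $t_k\in[c\sqrt{a_k},C\sqrt{a_k}]$. If it decorates a vertex of the triangle labelled $j$, then $a_k<a_j$ and $t_k\le t_j/100$.
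\end{theorem}

\begin{remark}
The index $3k-4$ comes from counting. A regular cluster with connected boundary and $k-1$ bounded faces has $2k-4$ vertices. These can receive the regions $k,\dots,3k-5$, and the next region has to be nested in one of them.
\end{remark}

\begin{proof}
Fix $\sigma>0$ small in terms of the absolute constants below, and let $\eps$ and $\lambda=c_0+\eps^2$ be given by Theorem~\ref{th:corner}. Then fix $\tau>0$ with $\sqrt\tau$ much smaller than $\eps^2$, and put $\theta:=\tau^2$. By \eqref{eq:decay}, $a_k\le\theta^g\eta$ when $k-2\ge3^g(K-1)$, so
\begin{equation}\label{eq:tail}
\sum_{k>K}\sqrt{a_k}\le4K\sqrt\eta .
\end{equation}

{\sc Step 1: the relaxed problem.} For $k>K$ put $\Lambda_k:=4/\sqrt{a_k}$ and $\varphi_k(b):=\omega_k(b-a_k)$. Thus $\varphi_k(0)=\lambda\sqrt{a_k}$ and $\varphi_k(a_k)=0$. The function $\omega_k$ is subadditive, because it is concave and monotone on each half-line and vanishes at $0$. Hence
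\begin{equation}\label{eq:phi}
\varphi_k(b+x)-\varphi_k(b)\le\omega_k(x).
\end{equation}
Among $N$-clusters with $|E_k|=a_k$ for $k\le K$, we minimize
\[
J(\vec E):=P(\vec E)+\sum_{k>K}\varphi_k(|E_k|).
\]
If $k>K$ and $|E_k|>2a_k$, merging $E_k$ into $E_0$ strictly lowers $J$. So we may restrict to clusters with $|E_k|\le2a_k$, and every minimizer satisfies this bound. By Theorem~\ref{th:known}(ii), a minimizing sequence can be chosen inside a fixed disc. Compactness, semicontinuity and \eqref{eq:tail} then give a minimizer.

We shall prove that, for small $\eta$, every minimizer of $J$ has the areas $(a_k)$ and the stated structure. This suffices: $\min J$ is then the least perimeter for these areas, so every minimal cluster minimizes $J$. Consider therefore a sequence $\eta_n\to0$, with admissible areas and minimizers $\vec E^n$ of $J$. It is enough to reach the conclusion along a subsequence.

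{\sc Step 2: quasiminimality.} By \eqref{eq:tail}, the clusters $(E_1^n,\dots,E_K^n)$ form a minimizing sequence for the areas $a_1,\dots,a_K$. Only one of the clusters provided by Theorem~\ref{th:known}(iii) is nonempty. Otherwise we could replace them by bounded minimal clusters and place these apart, obtaining a minimal $K$-cluster with disconnected boundary. So, up to translations and a subsequence, $E_k^n\to F_k$ in $L^1$ for $k\le K$, where $\vec F$ is minimal. It is regular, and by Euler's formula it has at least $2K-2$ vertices.

The indicator functions of $F_1,\dots,F_K$ have linearly independent gradients. So there are smooth compactly supported fields $X_j$ with $\int_{F_i}\operatorname{div}X_j=\delta_{ij}$. Let $\vec E'$ be a cluster whose first $K$ regions are close to $\vec F$ in $L^1$. By the inverse function theorem, uniformly in $\vec E'$, there is a map $\mathrm{id}+\sum s_jX_j$ that restores the areas $a_1,\dots,a_K$, with $|s|$ bounded by a multiple of the area error. It multiplies all lengths and areas by factors that differ from $1$ by at most a multiple of $|s|$. If $J(\vec E')\le J(\vec E^n)$, then $P(\vec E')$ and $\sum_{k>K}\Lambda_k|E'_k|$ are bounded, so $J$ increases by at most a multiple of $|s|$.

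Hence there are $L,\delta_0>0$, independent of $n$, with the following property. Put $\Lambda_k:=L$ and $\varphi_k(b):=L|b-a_k|$ for $1\le k\le K$. Then, for large $n$, the cluster $\vec E^n$ minimizes
\[
\tilde J(\vec E'):=P(\vec E')+\sum_{k\ge1}\varphi_k(|E'_k|)
\]
among all clusters that differ from it on a set of area at most $\delta_0$. Fix $R$ with $\pi R^2\le\min\{\delta_0,L^{-2}\}$. By \eqref{eq:phi} and the bound $|E_k^n|\le2a_k$, the cluster $\vec E^n$ is quasiminimal with price $\lambda$ at scale $R$.

{\sc Step 3: the tree of triangles.} Apply Lemma~\ref{lm:conv} in a large disc, and Lemma~\ref{lm:inf} with $i=j=0$ outside it. For large $n$, the cluster $\vec E:=\vec E^n$ coincides with a regular $K$-cluster $\vec F^K$, of the same combinatorial type as $\vec F$, outside discs of infinitesimal radii around the vertices. Fix $\rho_*\le R$, independent of $n$, so small that $\vec F^K$ is a triod in each of the disjoint discs $B_{\rho_*}(v)$ around its vertices, and that $(L+|\gamma|)\rho_*\le\eps$ for these triods. Then each $(v,\rho_*/20)$ is an $\eps$-corner.

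Applying Theorem~\ref{th:corner} recursively gives a family of vertices $v$, each with a triod $\vec Y_v$ of parameter $\gamma_v$. A vertex is either undecorated, and we put $t_v:=0$, or it carries a labelled triangle of parameter $t_v$, whose three vertices are its children. Put $R_v:=\rho_*$ for the vertices of $\vec F^K$, and $R_v:=t_{v'}/4$ for a child of $v'$. Let $\Gamma_v$ be the largest among $|\gamma_v|$ and the weights of the three labels of $\vec Y_v$. By construction:
\begin{itemize}
\item $\vec E=\vec Y_v$ in $B_{R_v}(v)\setminus B_{t_v}(v)$, with $t_v\le R_v/20$;
\item $\vec E=\vec Y_v^{t_v}$ in $B_{t_v}(v)$ outside three discs of radius $\sigma t_v$;
\item $\Gamma_vt_v\le\eps$ and $\Gamma_vR_v\le C$;
\item $t_v\le\sigma t_{v'}$ if $v$ is a child of $v'$;
\item the discs $B_{R_v}(v)$ of two vertices are disjoint unless one descends from the other.
\end{itemize}
The total area of the discs $B_{R_v}(v)$ of a given depth tends to zero. So, up to a null set, $\vec E$ results from $\vec F^K$ by performing all these decorations. It remains to show that each label $k>K$ occurs exactly once, with the right area, and that no other label occurs.

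{\sc Step 4: the labels that occur.} Let $v$ carry a triangle labelled $k$, and put
\[
b_v:=|E_k\cap B_{t_v}(v)|=|W|t_v^2(1+O(\sigma)).
\]
Write $\tilde J_k$ for $\tilde J$ without the term $\varphi_k$. By \eqref{eq:cost}, \eqref{eq:phi} and Lemma~\ref{lm:dens}:
\begin{itemize}
\item[(E)] erasing the triangle, that is, replacing $\vec E$ by $\vec Y_v$ in $B_{t_v}(v)$, lowers $\tilde J_k$ by at least $(c_0-C\sigma)\sqrt{b_v}$;
\item[(I)] decorating an undecorated vertex $v$ with a triangle of label $k$ and area $a\le cR_v^2$ raises $\tilde J_k$ by at most $c_0\sqrt a+C\Gamma_va$.
\end{itemize}
From (E) and minimality we get $\Lambda_k\sqrt{b_v}\ge8/5$. For $k\le K$ the left-hand side is at most $1$. Hence $k>K$, and
\[
\tfrac4{25}a_k\le b_v\le2a_k .
\]
Thus $t_v$ is comparable to $\sqrt{a_k}$. Since $\sigma$ is small, the prescribed areas strictly decrease, and the labels strictly increase, along every branch of the tree.

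The label $k$ therefore occurs at no more than $12$ vertices. Their discs $B_{R_v}(v)$ are disjoint, and $b:=|E_k|=\sum_vb_v$. Erase all these triangles, and insert at one of their vertices a triangle of area $a_k$. Its parameter is at most $3t_v$, so (I) applies. We obtain
\begin{equation}\label{eq:merge}
c_0\sum_v\sqrt{b_v}+\varphi_k(b)\le(c_0+C\sigma)\sqrt{a_k}.
\end{equation}
On the other hand, $\varphi_k(b)\ge c_0|b-a_k|/\sqrt{a_k}$ and $b\ge\frac4{25}a_k$. Hence
\[
c_0\sqrt b+\varphi_k(b)\ge c_0\sqrt{a_k}+\tfrac27c_0\,\frac{|b-a_k|}{\sqrt{a_k}} .
\]
If $k$ occurred more than once, we would have $\sum_v\sqrt{b_v}\ge\sqrt b+\frac15\sqrt{a_k}$, contradicting \eqref{eq:merge}. So $k$ occurs once, and $|b-a_k|\le C\sigma a_k$.

In this range $\varphi_k(b)=4|b-a_k|/\sqrt{a_k}$, while the sides of the triangle have curvature less than $1/\sqrt{a_k}$. The weights of the three labels of $\vec Y_v$ are at most $C\eps/\sqrt{a_k}$. If $b\ne a_k$, moving the middle of a side slightly would therefore lower $\tilde J$. Hence $|E_k|=a_k$.

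{\sc Step 5: every label occurs.} Suppose not, and let $k>K$ be the first missing label. Let $p$ be the largest index greater than $K$ with $a_p\ge a_k/\tau$, or $p:=K$ if there is none. Then $p<k$ and $a_{p+1}<a_k/\tau$. By \eqref{eq:decay},
\[
a_j\le\theta a_{p+1}<\tau a_k\qquad\text{for all }j\ge3p-1 .
\]
In particular $k\le3p-2$.

All labels up to $p$ occur, and labels increase along branches. Decorating $\vec F^K$ with the labels $K+1,\dots,p$ thus gives a regular cluster with at least $2p-2$ vertices. There are only $2p-3$ indices in $\{p+1,\dots,3p-2\}\setminus\{k\}$. So one of these vertices, say $v$, is undecorated or carries a label $j\ge3p-1$. In either case $t_v\le C\sqrt{\tau a_k}$.

The vertex $v$ belongs to $\vec F^K$ or to a triangle whose prescribed area is at least $a_k/\tau$. For large $n$ we therefore have $R_v\ge c\sqrt{a_k/\tau}$, and so $\Gamma_v\le C\sqrt{\tau/a_k}$. Replacing $\vec E$ by $\vec Y_v$ in $B_{t_v}(v)$ raises $\tilde J$ by at most $Ct_v$, by Lemma~\ref{lm:dens}. Now insert at $v$ a triangle of label $k$ and area $a_k$. By (I), the total change of $\tilde J$ is at most
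\[
(c_0+C\sqrt\tau-\lambda)\sqrt{a_k}=(C\sqrt\tau-\eps^2)\sqrt{a_k}<0,
\]
a contradiction.

So every label $k>K$ occurs once, with area $a_k$. Since labels increase along branches, the decorations can be performed in the order of their labels. Hence $\vec E$ is Apollonian with base $\vec F^K$.
\end{proof}

Let $\mathcal C(\vec E)$ be the set of points each neighbourhood of which meets infinitely many regions in positive area.

\begin{corollary}[regularity and connectedness]\label{co:reg}
Let $\vec E$ be a minimal cluster as in Theorem~\ref{th:main}.
\begin{itemize}
\item[(i)] The cluster is bounded. Outside the compact set $\mathcal C(\vec E)$, its boundary is a locally finite union of circular arcs meeting in threes at $120$ degrees.
\item[(ii)] If $\sum_ka_k^{s/2}<\infty$, then $\HH^s(\mathcal C(\vec E))=0$. In particular $P(E_k)=\HH^1(\partial E_k)$ for every $k$, where $\partial E_k:=\overline{\partial^*E_k}$.
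\item[(iii)] The regions $E_k$ with $k>K$ are connected. If $K\le3$, so are all the other regions, including $E_0$.
\end{itemize}
\end{corollary}

\begin{proof}
A point of $\mathcal C(\vec E)$ lies in the discs $\bar B_{t_v}(v)$ of infinitely many triangles. Near any other point, $\vec E$ agrees with some $\vec F^m$. Since $t_k\le C\sqrt{a_k}$, this proves (i) and (ii), where \eqref{eq:tail} allows $s=1$.

For (iii), remove from a connected region of $\vec F^m$ the discs $\bar B_{t_v}(v)$ around its vertices. The remaining open set is connected. It increases with $m$, and it exhausts the corresponding region of $\vec E$ up to a null set. For $K=2,3$ all regions of the base are connected by \cite{Foisy,Wich}.
\end{proof}

For these areas, part (ii) answers a question raised in \cite[Remark 3.2]{NPST2}.

\section{Basic examples}\label{sec:ex}

\subsection{Power laws}

Take $K=2$, $a_1=a_2=1$ and $a_k=(k-1)^{-\alpha}$ for $k\ge3$. Then $a_3=2^{-\alpha}$ and $a_{3k-4}\le2^{-\alpha}a_k$, so we obtain the following.

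\begin{corollary}
There is $\alpha_0$ such that, for all $\alpha\ge\alpha_0$ and $3\le N\le\infty$, every minimal $N$-cluster with areas $1,1,2^{-\alpha},3^{-\alpha},\dots$ is Apollonian and has a standard double bubble as its base. All its regions are connected, and $\dim\mathcal C(\vec E)\le2/\alpha$.
\end{corollary}

\subsection{A self-similar foam}

Theorem~\ref{th:main} does not say which vertices are decorated. In the next example there is no choice. Let $a_1=a_2=1$ and
\[
a_k:=q^{2g}\qquad\text{for }3^{g-1}\le k-2<3^g,\quad g\ge1 .
\]
We call $g$ the \emph{generation} of $k$. It contains $2\cdot3^{g-1}$ labels.

\begin{theorem}[self-similar foam]\label{th:selfsimilar}
Let $q>0$ be sufficiently small, and let $N=\infty$ or $N=3^G+1$ with $G\ge1$. The minimal cluster with these areas is unique, up to isometries and permutations of equal areas. It is obtained from a standard double bubble by decorating, at the $g$-th stage, \emph{every} existing vertex with a triangle of generation $g$.

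If $N=\infty$, then $\mathcal C(\vec E)$ is a Cantor set and
\[
0<\HH^d(\mathcal C(\vec E))<\infty,\qquad d=\frac{\log3}{\log(1/q)} .
\]
\end{theorem}

\begin{proof}
We have $a_{3k-4}=q^2a_k$, so Theorem~\ref{th:main} applies.

{\sc Step 1: the tree.} Give depth $1$ to the two vertices of the base. Areas strictly decrease along branches, so the generation of a triangle is at least its depth. There are $3^g-1$ labels of generation at most $g$, and at most $3^g-1$ vertices of depth at most $g$. Hence all these vertices are decorated, and depth equals generation.

For $N=\infty$, the points of $\mathcal C(\vec E)$ correspond to the infinite branches of the tree. If two branches separate after depth $g$, the distance between the two points is comparable to $q^g$. So $\mathcal C(\vec E)$ is bi-Lipschitz equivalent to two copies of $\{1,2,3\}^{\N}$ with the ultrametric of ratio $q$. This space has positive and finite $\HH^d$ measure.

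{\sc Step 2: uniqueness.} Consider a standard double bubble with chord of length $2\ell$, whose inner arc makes an angle $\beta$ with the chord. Its areas are
\[
\ell^2\big(A(\tfrac{2\pi}3-\beta)+A(\beta)\big),\qquad \ell^2\big(A(\tfrac{2\pi}3+\beta)-A(\beta)\big),
\]
where $A(x):=(x-\sin x\cos x)/\sin^2x$. The areas determine the double bubble \cite{Foisy}, and $A'(2\pi/3)>A'(0)$. So $(\ell,\beta)$ is a smooth function of the areas near $(1,1)$. The areas of our base are $1+O(q^2)$.

At a vertex $v$ of depth $g$, the parameter $t_v$ is comparable to $q^g$, and $|\gamma_v|\le Cq^{1-g}$. By scaling, the parameter $\gamma$ of the $l$-th child of $v$ is $\psi_l(\gamma_vt_v)/t_v$. The area that the triangle takes from its $l$-th neighbour is $t_v^2f_l(\gamma_vt_v)$. Here $\psi_l$ and $f_l$ are fixed smooth functions near $0$, with $\sum_lf_l(0)=|W|$.

Let primes refer to a second minimizer, with the two trees identified. Let $\Delta$ be the supremum of $|\ell-\ell'|+|\beta-\beta'|$ and of the numbers $q^{-g}|t_v-t_v'|$. It is finite. Put $\Delta_v:=q^{g-1}|\gamma_v-\gamma'_v|$. At depth $1$ we have $\Delta_v\le C\Delta$, and a child of $v$ has the corresponding quantity at most $C(\Delta+q\Delta_v)$. For small $q$ it follows that $\Delta_v\le C\Delta$ at every vertex.

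The area of the region at $v$ is that of its triangle minus the pieces taken by descendants, of which at most $3^j$ have depth $g+j$. This area is the same in both minimizers, so
\[
|t_v^2-t_v'^2|\le C\Delta q^{2g+1}+C\Delta\sum_{j\ge1}3^jq^{2(g+j)} .
\]
Hence $q^{-g}|t_v-t'_v|\le Cq\Delta$. In the same way, $|\ell-\ell'|+|\beta-\beta'|\le Cq^2\Delta$. Thus $\Delta\le Cq\Delta$, which gives $\Delta=0$.
\end{proof}

Since $\sum_ka_k^{s/2}<\infty$ exactly for $s>d$, this example shows that the dimension bound in Corollary~\ref{co:reg}(ii) is sharp.

\appendix

\section{Auxiliary lemmata}

Both lemmata are forms of known facts on foam equilibrium. The linear description of circles is used in \cite{Mouk,MN}, and Lemma~\ref{lm:balance} is a planar version of the flux formula of \cite{KKS}.

An oriented circle or line is the zero set of a unique function
\[
h(z)=\tfrac A2|z|^2+B\cdot z+D,\qquad |B|^2-2AD=1,
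\]
so that $\nabla h$ is its unit normal. Write $h_{ij}=-h_{ji}$ for the function of an arc separating the regions $i$ and $j$, taken positive on the side of $i$. Three circles are \emph{balanced} if $h_{12}+h_{23}+h_{31}=0$. Comparing gradients and Hessians shows that three circles through a point are balanced exactly when they bound a triod there. A M\"obius map $\Phi$ acts linearly on these functions by $h\mapsto(h\circ\Phi)/|\Phi'|$, and it preserves their normalization.

\begin{lemma}[decoration]\label{lm:decor}
Let $h_{ij}$ be the circles of a triod $\Phi(\vec S)$. Let $h_{*1},h_{*2},h_{*3}$ be circles with $h_{*i}+h_{ij}+h_{j*}=0$ for all $i\ne j$. If the sets $\Phi^{-1}(\{h_{*i}>0\})$ are discs, their intersection is $tW$ for some $t>0$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is the identity, so that $h_{ij}=(e_i-e_j)\cdot z$. Then $h_{*i}+e_i\cdot z=\frac A2|z|^2+B\cdot z+D$ does not depend on $i$. The three conditions $|B-e_i|^2-2AD=1$ give $B=0$ and $AD=-1/3$. By assumption $A<0$. With $t:=-1/A$ we find $h_{*i}=(t^2-|z+te_i|^2)/(2t)$.
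\end{proof}

\begin{lemma}[balancing]\label{lm:balance}
Let $\vec E$ be quasiminimal at scale $R$. Suppose that, in a neighbourhood of the closure of an annulus of outer radius at most $R$, its boundary consists of three circular arcs, each crossing the annulus once. Then their circles are balanced.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff, equal to $1$ near the closed inner disc and supported in the outer one. Let $\psi$ be one of the functions $1$, $x$, $y$, $|z|^2/2$. The flow of $X:=\nabla^\perp(\chi\psi)$ preserves all areas and is rigid on the inner disc. By \eqref{eq:Q2}, the first variations of the lengths of the three arcs sum to zero.

Orient each arc outwards from its inner endpoint $z_0$. Let $T$ be its unit tangent, $\nu:=T^\perp$ and $T'=\kappa\nu$. Its first variation is
\[
-X(z_0)\cdot T(z_0)-\kappa\int X\cdot\nu\,ds=\partial_\nu\psi(z_0)+\kappa\psi(z_0).
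\]
If $h$ is the function of the circle with $\nabla h=\nu$, then $A=-\kappa$. For the four choices of $\psi$, the last expression equals $-A$, the two components of $B$, and $-D$. Hence the three functions $h$ sum to zero.
\end{proof}

\end{document}
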